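\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\Q{\mathbb Q}
\def\cQ{\mathcal Q}\def\cB{\mathcal B}\def\cP{\mathcal P}
\def\e{\epsilon}

\title{Periodic Billiard Paths in Generic Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge3$, a generic $n$-gon in the sense of Baire has a sequence of stable periodic billiard paths which equidistributes in phase space. In particular, periodic paths are dense in the phase space of a generic triangle. For every $m$, the triangles with at least $m$ stable periodic paths form an open dense set which contains all but countably many isosceles shapes. The main argument rescales a perturbed rational polygon along a Teichm\"uller geodesic and finds a version of Fagnano's path in the limit.
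\end{abstract}

\section{Introduction}

How many periodic billiard paths does a polygon have, and where do they go? For a rational polygon, one whose angles lie in $\pi\Q$, there is a good answer. Masur \cite{M2} proved that the periodic directions are dense. Boshernitzan, Galperin, Kr\"uger and Troubetzkoy \cite{BGKT} proved that the periodic paths are dense in phase space.

For irrational polygons, most of the effort has gone into finding a single path. Acute triangles have Fagnano's path, and families of paths in obtuse triangles appear in \cite{GSV} and \cite{HH}. Computer-assisted proofs cover the triangles with angles up to $100$ degrees \cite{S} and up to $112.3$ degrees \cite{TGMM}. Hooper and Schwartz \cite{HS} showed that the isosceles triangles have a neighborhood in which every triangle has a periodic path. A 2026 preprint of Forni \cite{Fo2} presents a non-constructive argument that every polygon has at least one. That statement contains the existence results just listed, and it leaves open the number and location of the paths. We make no use of it.

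More paths are known in special cases. Almost every perpendicular path in a right triangle is periodic \cite{CHK}, and Troubetzkoy \cite{T1,T2} obtained density in phase space for irrational right triangles. Hooper \cite{H2} found open sets of polygons in which the number of periodic paths grows superlinearly with length. To our knowledge, density in phase space has been known only for a meagre set of polygons.

Approximation by rational polygons shows that a generic polygon is transitive \cite{ZK} and ergodic \cite{KMS}. For periodic paths this method meets an obstacle. Call a periodic path \emph{stable} if its sequence of sides is realized by a periodic path in every nearby polygon. A rational polygon need not have any stable path: right triangles have none \cite{H1}, and neither do certain isosceles triangles \cite{HS}. We get around this by using the perturbation itself to create stable paths.

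Let $\cP_n\subset\R^{2n}$ be the open set of simple $n$-gons with no angle equal to $\pi$. Let $\lambda_P$ be the uniform probability measure on the phase space $P\times S^1$. A periodic path $\gamma$ gives a probability measure $\lambda_\gamma$ on $P\times S^1$, namely normalized arc length. We count periodic paths by their primitive sequences of sides.

\begin{theorem}\label{main}
For every $n\ge3$ there is a dense $G_\delta$ subset of $\cP_n$, each member $P$ of which has stable periodic billiard paths $\gamma_1,\gamma_2,\dots$ with $\lambda_{\gamma_j}\to\lambda_P$ weakly. In particular, $P$ has infinitely many periodic paths, and they are dense in its phase space.
\end{theorem}

Fix a metric $d$ for the weak topology on probability measures on $\R^2\times S^1$. Theorem \ref{main} follows from Baire's theorem and the next statement.

\begin{theorem}\label{opendense}
For every $n\ge3$ and $\rho>0$, the polygons $P$ having a stable periodic path $\gamma$ with $d(\lambda_\gamma,\lambda_P)<\rho$ form an open dense subset of $\cP_n$.
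\end{theorem}

A separate and elementary argument treats the isosceles triangles.

\begin{theorem}\label{isos}
Let $T$ be an isosceles triangle whose base angle has transcendental cosine. Then $T$ has infinitely many stable periodic paths. Hence, for every $m$, all triangles sufficiently close to $T$ have at least $m$ periodic paths.
\end{theorem}

In the language of \cite{HS}, the points covered by at least $m$ open orbit tiles form a dense set in the whole parameter space of triangles. This set misses only countably many points of the isosceles line.

\medskip\noindent{\bf Remark:}
One would like periodic paths to be dense in every polygon. We do not prove this, nor that the set in Theorem \ref{main} has positive measure. Theorem \ref{isos} omits countably many shapes, including the rational ones.

\subsection{Overview of the Proof}

Let $P_0$ be a rational polygon whose angles, divided by $\pi$, have even least common denominator $N$. It unfolds to a translation surface $S$ made of $2N$ copies of $P_0$. The surface $S$ has a half-turn symmetry, and we call the quotient $Q_0$. In \S\ref{flat} we single out a class of \emph{admissible} strata of such quotients.

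\begin{theorem}[Dense Orbit]\label{dense}
Every nonempty open subset of $\cP_n$ contains rational polygons $P_0$, with $N$ an arbitrarily large power of $2$, such that $Q_0$ lies in an admissible stratum $\cQ$ and has dense $SL_2(\R)$-orbit there.
\end{theorem}

Now tilt one side of $P_0$ slightly, to get $P_\e$, and view the resulting surface through the map $g_t(x,y)=(e^{-t}x,e^ty)$. Under $g_t$, tiny rotations come to look like vertical shears. In the limit we see a surface $X\in\cQ$ together with a deformation $\phi$ which we call a \emph{bend}. We call $(X,\phi)$ a \emph{limit pair}. The shears in $\phi$ are recorded by its \emph{shear class}. We say that $\phi$ \emph{closes} if some multiple of it creates a null-homologous closed geodesic. Exact definitions are in \S\ref{bends} and \S\ref{setup}.

The horizontal direction on $S$ folds to finitely many directions in $P_0$. So normalized area on $S$ gives a measure $\lambda_S$ on $P_0\times S^1$.

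\begin{theorem}[Rescaling]\label{rescale}
Let $P_0$ be as in Theorem \ref{dense}. After almost any rotation of $P_0$, the following hold.
\begin{enumerate}
\item For every set $\mathcal E\subset\cQ$ of full measure, there is a limit pair $(X,\phi)$ such that $X\in\mathcal E$ and $\phi$ has nonzero shear class.
\item If some limit pair closes, then there are $\e_j\to0$ and stable periodic paths $\gamma_j$ in $P_{\e_j}$ with $\lambda_{\gamma_j}\to\lambda_S$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Closing]\label{closing}
For almost every $X$ in an admissible stratum, every bend of $X$ with nonzero shear class closes.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{opendense}]
A stable path can be chosen to vary continuously with the polygon (\S\ref{stab}), so the set is open. The measure $\lambda_S$ is the product of normalized area on $P_0$ with a measure on $S^1$ which is invariant under rotation by $2\pi/N$. So in any given open set we can choose $P_0$ as in Theorem \ref{rescale}, with $N$ so large that $d(\lambda_S,\lambda_{P_0})<\rho$. Theorem \ref{closing} and Statement 1 give a limit pair which closes. By Statement 2, the polygons $P_{\e_j}$ belong to our set for large $j$.
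\end{proof}

Several ideas come from earlier work. The proof of Theorem \ref{dense} follows the method of Mirzakhani and Wright \cite{MW}. Hooper and Schwartz \cite{HS} study paths of length about $k$ under perturbations of size about $k^{-2}$, and the same quadratic scale appears here. A limiting geometry with shears in place of rotations also occurs in \cite{Fo2}. Our closed geodesic is modeled on Fagnano's path and on its relatives in \cite{GSV} and \cite[\S4.1]{HS}.

\subsection{Paper Outline}

\S\ref{back} collects background and defines bends. Theorems \ref{dense} and \ref{rescale} are proved in \S\ref{sdense} and \S\ref{srescale}. In \S\ref{smodel} we build one explicit bend which closes, and in \S\ref{sclosing} we deduce Theorem \ref{closing} from it. Theorem \ref{isos} is proved in \S\ref{sisos}, which uses only \S\ref{stab}.

\section{Billiard Paths and Bends}\label{back}

\subsection{Unfoldings and Stability}\label{stab}

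Consider a surface glued from plane triangles by affine maps, and a closed geodesic on it. Geodesics always avoid the vertices. Lay out in the plane the triangles crossed in one period, and suppose that the holonomy, which carries the first edge to the last, is a translation. The geodesic becomes a line parallel to this translation, strictly separating the left endpoints of the crossed edges from the right endpoints. Conversely, such a line gives a closed geodesic. This yields the following principle.

\medskip\noindent{\bf Persistence:}
\emph{A closed geodesic whose holonomy is a translation survives any sufficiently small motion of the vertices which keeps the holonomy a translation. It can be chosen to move continuously.}

\medskip
Let $DP$ be the double of $P$, with its vertices removed. Closed geodesics on $DP$ fold to periodic billiard paths. The next criterion is standard; compare \cite[\S9.1]{HS}.

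\begin{lemma}\label{stable}
A null-homologous closed geodesic on $DP$ folds to a stable path.
\end{lemma}

\begin{proof}
The linear part of the holonomy takes values in an abelian group. So it is trivial on our curve whatever the shape of $P$, and Persistence applies.
\end{proof}

\subsection{Flat Surfaces}\label{flat}

A \emph{half-translation surface} is a closed oriented surface glued from polygons by translations and half-turns. Those with a given list of cone angles form a \emph{stratum}. We scale surfaces to have area $1$. The group $SL_2(\R)$ acts on each stratum, and we write
$$g_t(x,y)=(e^{-t}x,e^ty),\qquad h_u(x,y)=(x+uy,y).$$

Call a stratum \emph{admissible} if its genus is at least $6$ and its cone angles are $a\pi,b_1\pi,\dots,b_r\pi$, where
\begin{equation}\label{adm}
r\ge3\text{ is odd},\qquad b_i\equiv1\!\!\pmod 4,\qquad a\ge r+6,\qquad a,\,a-4\notin\{b_1,\dots,b_r\}.
\end{equation}
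The Gauss--Bonnet formula gives $a\equiv r+6\pmod4$. Thus all the cone angles are odd multiples of $\pi$. A surface in such a stratum has a connected double cover, branched at every cone point, which is a translation surface. The anti-invariant part $H^-$ of the first cohomology of this cover provides period coordinates.

We quote the following results. Those concerning translation surfaces will be applied to the double covers.

\begin{itemize}
\item[(A)] A stratum of genus at least $5$ is connected if some odd multiple of $\pi$ occurs exactly once among its cone angles. This is a case of Lanneau's classification \cite{L}.
\item[(B)] A connected stratum carries an $SL_2(\R)$-invariant probability measure $\mu$ in the Lebesgue class, and $g_t$ is ergodic for it \cite{M1,V}.
\item[(C)] On any translation surface, the flow in almost every direction is uniquely ergodic \cite{KMS}.
\item[(D)] The $GL_2^+(\R)$-orbit closure of a translation surface is an immersed submanifold, cut out locally by real linear equations in period coordinates \cite{EM,EMM}. The equations can be taken to have algebraic coefficients, so there are countably many orbit closures. The image $V$ of the tangent space in absolute cohomology and its distinct Galois conjugates are flat bundles whose sum is direct \cite{W}. At every point of the orbit closure, each of these bundles is the sum of its intersections with $H^{1,0}$ and $H^{0,1}$ \cite{Fi}.
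\item[(E)] For every translation surface and almost every rotation of it, the forward $g_t$-orbit equidistributes for the natural probability measure on the orbit closure \cite{CE}.
\item[(F)] For any ergodic $g_t$-invariant probability measure, the top Lyapunov exponent of parallel transport on $H^1$, in the Hodge norm, is $1$ and is simple \cite{Fo1}. It is attained by the class $[dx]$.
\end{itemize}

\subsection{Bends}\label{bends}

Let $X$ lie in an admissible stratum $\cQ$. Let $X^\circ$ be the complement of the cone points, and let $\widetilde X$ be its universal cover. The \emph{vertices} of $\widetilde X$ are the lifts of the cone points to its metric completion. The developing map $(x,y)$ extends to the vertices. Each deck transformation $g$ satisfies
$$(x,y)\circ g=\chi(g)\,(x,y)+\text{const},\qquad \chi(g)=\pm1.$$

A \emph{bend} of $X$ is a real function $\phi$ on the vertices, taken modulo linear combinations of $1$ and $x$, such that
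\begin{equation}\label{bend}
\phi\circ g=\chi(g)\bigl(\phi+c(g)\,x\bigr)+b(g)
\end{equation}
for some numbers $b(g)$ and $c(g)$. If the developing map is negated, so is $\phi$. The function $c$ is a homomorphism, and we call $c\in H^1(X^\circ;\R)$ the \emph{shear class}.

The numbers $b(g),c(g)$ can be prescribed freely on a free generating set of the deck group. They determine $\phi$, because the stabilizer of each vertex is generated by an element with $\chi=-1$. Hence the bends form a vector bundle $\cB$ over $\cQ$. A triangulation of $X$ by saddle connections persists on nearby surfaces and identifies their vertices with those of $X$. Convergence in $\cB$ means that suitable representatives converge at each vertex. We fix a continuous norm on $\cB$. The bends with $c=0$ form the subbundle
\begin{equation}\label{B0}
\cB^0=H^-_{\R}/\R[dx].
\end{equation}

Given a triangulation, we can extend $\phi$ affinely over each triangle. Then
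\begin{equation}\label{FG}
d\phi=F\,dx+G\,dy,\qquad F\circ g=F+c(g),\qquad G\circ g=G,
\end{equation}
where $F$ and $G$ are constant on each triangle.

Suppose that every triangle stays positively oriented when its vertices are moved from $(x,y)$ to $(x,y+\phi)$. By (\ref{bend}), the new triangles define an affine structure $X_\phi$ on $X^\circ$, with linear holonomy
$$g\longmapsto\chi(g)\begin{pmatrix}1&0\\c(g)&1\end{pmatrix}.$$
We say that $(X,\phi)$ \emph{closes} if, for some $\tau\in\R$ and some triangulation, $X_{\tau\phi}$ is defined and has a closed geodesic which is null-homologous in $X^\circ$.

A lower triangular map $p(x,y)=(kx,k^{-1}y+\beta x)$, with $k>0$, acts on $\cB$ by $p(X,\phi)=(pX,k\phi)$. This action preserves the shear class.

\begin{lemma}\label{open}
The set of pairs which close is open in $\cB$. It is invariant under lower triangular maps and under multiplication of $\phi$ by nonzero constants.
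\end{lemma}

\begin{proof}
The linear holonomy is abelian, so the holonomy of a null-homologous curve is a translation for every bend. Persistence gives openness. The map $p$ carries $X_{\tau\phi}$ affinely onto $(pX)_{k^{-1}\tau\phi}$, and constants can be absorbed in $\tau$.
\end{proof}

\begin{lemma}[Growth]\label{growth}
For each compact $K\subset\cQ$ there is a constant $C_K\ge1$ with the following properties.
\begin{enumerate}
\item A bend over $K$ whose shear class is integral and nonzero has norm at least $1/C_K$.
\item If $s\ge0$ and $X,g_sX\in K$, then $g_s$ multiplies the norm of a bend of $X$ by at most $C_Ke^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement holds because $\phi\mapsto c$ is a continuous bundle map and the integral classes form a lattice.

For the second, use triangulations of bounded geometry on $X$ and $g_sX$. The norm over $g_sX$ is controlled by the values of any representative at boundedly many vertices. These are joined to a base point by paths crossing boundedly many triangles of $g_sX$. The same paths cross $O(e^s)$ triangles of $X$. Choose the representative with $\phi=F=0$ at the base point. Both $G$ and the jumps of $F$ across edges are $O(\|\phi\|)$. So $\phi=O(e^{2s}\|\phi\|)$ at the vertices in question. Finally, $g_s$ multiplies $\phi$ by $e^{-s}$.
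\end{proof}

\section{Proof of Theorem \ref{dense}}\label{sdense}

\subsection{Choosing the Angles}

In the given open set, take a polygon with angles $\pi q_1,\dots,\pi q_n$ such that $1,q_1,\dots,q_{n-1}$ are rationally independent. We have $\sum q_j=n-2$. By Kronecker's theorem there are integers $l\equiv2\pmod4$ and $k_1,\dots,k_n$ with
\begin{equation}\label{kron}
|lq_j-k_j|<\min(q_j,1/n),\qquad j=1,\dots,n.
\end{equation}
Keep these integers fixed. Let $N$ be a large power of $2$, and change the polygon slightly so that $q_j=a_j/N$ and (\ref{kron}) still holds. If $n$ is even, take $a_1,\dots,a_{n-1}\equiv1\pmod 4$. If $n$ is odd, take $a_1\equiv2\pmod8$ and $a_2,\dots,a_{n-1}\equiv1\pmod4$. In both cases $a_n$ is odd.

By the Schwarz--Christoffel formula, the unfolding and its $1$-form are
$$S:\ w^N=\prod(z-z_j)^{a_j},\qquad \omega=\text{const}\cdot\frac{w\,dz}{\prod(z-z_j)},$$
with $z_1,\dots,z_n\in\R$. The surface $Q_0$ is the quotient by $w\mapsto-w$. An odd $a_j$ gives one cone point of $Q_0$, of angle $a_j\pi$. When $n$ is odd, $a_1$ gives two cone points of angle $a_1\pi/2$. Put $a=a_n$. Our original $q_n$ differed from $q_j$ and $q_j/2$ for all $j<n$, and the genus grows linearly with $N$. So the stratum $\cQ$ of $Q_0$ is admissible when $N$ is large.

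Let $\zeta=e^{2\pi i/N}$. Let $H_m\subset H^1(S;\C)$ be the space on which $w\mapsto\zeta w$ acts by $\zeta^m$. Then
$$H^-=\bigoplus_{m\in(\Z/N)^*}H_m.$$
The class $[\omega]$ lies in $H_1$. This space has dimension $n-2$, being the cohomology of a rank one local system on the sphere with $n$ nontrivial local monodromies.

The side lengths of polygons with our angles fill an open set in an $(n-2)$-dimensional subspace of $\R^n$. They are, up to fixed factors, periods of $\omega$. So the corresponding classes $[\omega]$ fill an open set in a real subspace which spans $H_1$ over $\C$. There are only countably many subspaces defined over $\overline\Q$. We choose the side lengths of $P_0$ so that every such subspace containing $[\omega]$ contains $H_1$.

\subsection{The Orbit Closure}

Let $V\subset H^-$ be the tangent space to the orbit closure of $S$. It contains $[\omega]$, so it contains $H_1$ by (D). We will show that $V=H^-$. The orbit closure of $Q_0$ is then open as well as closed, and it equals $\cQ$ by (A).

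An automorphism of $\C$ taking $\zeta$ to $\zeta^m$ takes $H_1$ to $H_m$. The conjugates of $V$ lie in $H^-$ and their sum is direct. So each $H_m$, for $m$ odd, lies in exactly one conjugate $V_m$, and each conjugate is the sum of the $H_m$ it contains. The set
$$\Gamma=\{m\in(\Z/N)^*:V_m=V\}$$
is a subgroup, and $V_m=V_{m'}$ exactly when $m/m'\in\Gamma$. Since $V$ is real, $-1\in\Gamma$. The cup product pairs $H_m$ only with $H_{-m}$, so distinct conjugates of $V$ are orthogonal.

Consider the function
$$f=w^l\prod(z-z_j)^{-k_j}.$$
By (\ref{kron}), the integer $\sum(lq_j-k_j)$ is $0$. So $f$ has no zero or pole over $z=\infty$. Over $z_j$, the forms $f^{\pm1}\omega$ behave like $(z-z_j)^{q_j\pm(lq_j-k_j)-1}dz$, and the exponent exceeds $-1$. Therefore
$$\alpha=f\omega\in H_{1+l},\qquad \beta=f^{-1}\omega\in H_{1-l}$$
are holomorphic.

Let $\alpha_t$ be the $(1,0)$ part of the class $[\alpha]$ on $g_tS$. By (D), $[\alpha_t]\in V_{1+l}$ for all $t$. By the Ahlfors--Rauch variational formula, the derivative of $[\alpha_t]\cup[\beta]$ at $t=0$ is a nonzero constant times
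$$\int_S\alpha\beta\,\frac{\overline\omega}{\omega}=\int_S|\omega|^2\ne0.$$
So $V_{1+l}$ and $V_{1-l}$ are not orthogonal, and hence $(1+l)/(1-l)\in\Gamma$. Since $l\equiv2\pmod4$, this element is $5$ modulo $8$. Any such element, together with $-1$, generates $(\Z/N)^*$. Thus $V=H^-$. \qed

\section{The Rescaling Theorem}\label{srescale}

\subsection{Limit Pairs}\label{setup}

By (C) and (E), after almost any rotation of $P_0$ the horizontal flow on $S$ is uniquely ergodic and $g_tQ_0$ equidistributes for $\mu$. We fix such a rotation.

Form $P_\e$ by turning the line of one side of $P_0$ through the angle $\e/2$ about its midpoint. Glue copies of $P_\e$ in the pattern of $Q_0$ to get a Euclidean cone surface $Q_\e$. Away from its cone points, $Q_\e$ covers $DP_\e$. Let $z_\e=x_\e+iy_\e$ be its developing map on the vertices of the universal cover.

The linear part of one reflection has changed by a rotation through $\e$, and the others are unchanged. So every developed copy of $P_\e$ is a translate of $e^{i\e F}R(P_\e)$, where $R$ lies in a fixed finite dihedral group and $F$ changes by at most $1$ between adjacent copies. Moreover,
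$$z_\e\circ g=\chi(g)e^{i\e c(g)}z_\e+\text{const}$$
for an integral class $c$. This class is nonzero, because some cone angles vary with $\e$. Differentiating shows that
$$\phi_0=\frac{\partial y_\e}{\partial\e}\Big|_{\e=0}$$
is a bend of $Q_0$ with shear class $c$. Put $(X_t,\phi_t)=(g_tQ_0,e^{-t}\phi_0)$. A \emph{limit pair} is a limit in $\cB$ of $(X_t,\phi_t/\|\phi_t\|)$ along a sequence $t_j\to\infty$.

\subsection{Proof of Statement 1}

Suppose that every limit pair over $\mathcal E$ lies in $\cB^0$. Put $L(t)=\log\|\phi_t\|$. We will show that $L$ tends to $-\infty$ along a sequence of visits to a compact set. This contradicts the Growth Lemma.

By (F) and (\ref{B0}), parallel transport on $\cB^0$ has top exponent less than $1$. The action of $g_t$ includes an extra factor $e^{-t}$. So its top exponent on $\cB^0$ is less than $-\delta$, for some $\delta\in(0,1)$.

Let $\eta=\delta/10$, and choose a compact set $K$ whose interior has measure greater than $1-\eta$. For a sufficiently large $s>2\delta^{-1}\log C_K$, there is a compact set $A\subset\mathcal E$ with $\mu(A)>1-3\eta$ such that
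$$X,\,g_sX\in\operatorname{int}K,\qquad \bigl\|g_s|_{\cB^0(X)}\bigr\|<e^{-\delta s}\qquad\text{for all }X\in A.$$
There is then a closed neighborhood $O\subset K\cap g_{-s}K$ of $A$ such that
\begin{equation}\label{drop}
L(t+s)\le L(t)-\delta s\qquad\text{for all large $t$ with }X_t\in O.
\end{equation}
Indeed, otherwise we could extract a limit pair $(X,\phi)$ with $X\in A$ on which $g_s$ fails to contract by more than $e^{-\delta s}$. This pair would not lie in $\cB^0$.

By equidistribution, the times with $X_t\notin O$ have upper density at most $3\eta$. Take a large $t_1$ with $X_{t_1}\in O$. Let $t_{k+1}$ be the first time $t\ge t_k+s$ with $X_t\in O$. By (\ref{drop}) and the Growth Lemma,
$$L(t_{k+1})\le L(t_k)-\frac{\delta s}{2}+(t_{k+1}-t_k-s).$$
The last term is time spent outside $O$. Summing, we get
$$\limsup_{k\to\infty}\frac{L(t_k)}{t_k}\le-\frac\delta2(1-3\eta)+3\eta<0.$$
This is the contradiction we wanted. \qed

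\subsection{Proof of Statement 2}

Let $(X,\phi)$ be a limit pair along $t_j$, and suppose that it closes. Fix the corresponding $\tau$ and triangulation. Write $t=t_j$ and set
$$T=e^t,\qquad \e_j=\frac{\tau}{T^2\|\phi_t\|}.$$
The Growth Lemma gives $\e_j=O(T^{-2})$. For large $j$, the triangulation of $X$ gives a triangulation of $X_t$, and so one of $Q_0$. We use it to identify the vertices of the universal covers. Measured in $Q_0$, its edges have width $O(T)$ and height $O(1/T)$.

\begin{lemma}\label{taylor}
The developing maps can be normalized so that, for each vertex $p$,
$$g_t\,z_{s\e_j}(p)\longrightarrow(x,y+s\tau\phi)(p)$$
uniformly in $s\in[0,1]$. Here $(x,y)$ is the developing map of $X$.
\end{lemma}

\begin{proof}
Let all developing maps and bends vanish at a base vertex $o$. Fix an edge at $o$, and call a copy of $P_0$ in which it starts the base copy. Join $o$ to $p$ by an edge path independent of $j$. This path turns through a bounded angle at each vertex. Also, a segment of length $O(T)$ meets $O(T)$ copies of $P_0$. So a chain of $O(T)$ consecutively adjacent copies leads from the base copy to $p$, and it develops within bounded distance of the $x$-axis. Stepping from corner to corner along the chain gives
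$$z_\e(p)=\sum_k e^{i\e F_k}d_k(\e).$$
Here the $d_k$ come from a fixed finite list of smooth functions, $|F_{k+1}-F_k|\le1$, and the partial sums of $\operatorname{Im}d_k(0)$ are bounded.

We are free to choose $F_0$, by rotating the whole developing map through $\e F_0$. This adds $F_0x_0$ to $\phi_0$. When $F_0=0$, the formula gives $\phi_0(p)=O(T^2)$ for every $p$, and hence $\|\phi_t\|=O(T)$. Now choose $F_0$ so that $\phi_t/\|\phi_t\|\to\phi$ at each vertex. For this choice too, $\phi_0(p)=O(T\|\phi_t\|)=O(T^2)$. Some vertex has $|x_0(p)|$ comparable to $T$, so $F_0=O(T)$. Thus all the $F_k$ are $O(T)$.

For $\e=O(T^{-2})$, Taylor's formula gives
$$e^{i\e F_k}d_k(\e)=d_k(0)+\e\bigl(iF_kd_k(0)+d_k'(0)\bigr)-\tfrac12\e^2F_k^2d_k(0)+O(T^{-3}).$$
Summation by parts gives $\sum F_k^2\operatorname{Im}d_k(0)=O(T^2)$. Therefore
$$x_\e(p)=x_0(p)+O(1),\qquad y_\e(p)=y_0(p)+\e\phi_0(p)+O(T^{-2}).$$
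Apply $g_t$, and note that $T\e_j\phi_0=\tau\phi_t/\|\phi_t\|$.
\end{proof}

The signed area of each triangle of $X_{s\tau\phi}$ is an affine function of $s$, so it is positive for all $s\in[0,1]$. A triangulation by saddle connections can be followed along a family of cone surfaces until a triangle degenerates. So Lemma \ref{taylor} shows that, for large $j$, our triangulation survives from $Q_0$ to $Q_{\e_j}$.

Consider the triangles crossed by the null-homologous closed geodesic of $X_{\tau\phi}$. Their unfolding in $Q_{\e_j}$ has a translation as its holonomy. After we apply $g_t$, it converges to their unfolding in $X_{\tau\phi}$. By Persistence, $Q_{\e_j}$ has a null-homologous closed geodesic for large $j$. Its image in $DP_{\e_j}$ is also null-homologous. By Lemma \ref{stable}, it folds to a stable path $\gamma_j$.

It remains to locate $\gamma_j$. Its holonomy vector has height $O(1/T)$ and length bounded below. The copies of the polygon that it meets have turned by $\e_jF=O(1/T)$. Carry the geodesic to $Q_0$ by piecewise affine maps $P_{\e_j}\to P_0$ tending to the identity, and lift it to $S$. We obtain closed curves whose unit tangent vectors tend uniformly to $(1,0)$. Such curves spend a fraction $O(\rho)$ of their length within $\rho$ of the cone points. So any weak limit of their normalized arc length measures gives the cone points no mass and is invariant under the horizontal flow. By unique ergodicity it is normalized area. Hence $\lambda_{\gamma_j}\to\lambda_S$. \qed

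\section{The Model Surface}\label{smodel}

Fix an admissible stratum $\cQ$, with the notation of (\ref{adm}).

\subsection{Handles}\label{handles}

We use a case of the operation known as bubbling a handle \cite{KZ,L}. Write $a-4=2m-1$. Let $\cQ'$ be the stratum in which the angle $a\pi$ is replaced by $(2m-1)\pi$. It is connected by (A).

Let $Y$ be a scaled copy of a surface in $\cQ'$. Number the horizontal rays at the point of angle $(2m-1)\pi$ counterclockwise as $1,\dots,2m-1$. Suppose that the odd-numbered rays have initial segments of length $\ell$ which, apart from their common starting point, are disjoint and contain no cone point. Cut along these segments. The cone point splits into $m-1$ corners of angle $2\pi$ and one corner of angle $\pi$. Glue together the two sides of each corner of angle $2\pi$. Attach the two sides of the last corner to the two boundary circles of a horizontal cylinder, of circumference $\ell$, width $w$ and twist $\theta\in\R/\ell\Z$.

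The result lies in $\cQ$, and we call the new cylinder a \emph{handle}. The same construction can be made in any direction.

A handle can be recognized as follows. Each of its boundary circles is a single saddle connection at the point $v$ of angle $a\pi$. Outside the cylinder, $v$ has one sector of angle $\pi$ and one of angle $2m\pi$. Every second parallel ray in the large sector has an initial segment of length $\ell$, and these segments are disjoint and contain no cone point apart from $v$. Given these properties, we recover $Y$ by removing the cylinder, cutting along those segments, and gluing together the two sides of each of the $m$ corners of angle $2\pi$.

Thus handles persist under $SL_2(\R)$ and under small deformations. The direction, the numbers $\ell,w,\theta$, and $Y$ with its numbered rays are smooth local coordinates for a surface with a chosen handle. For a horizontal handle, $h_u$ fixes $\ell$ and $w$ and acts by
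\begin{equation}\label{horo}
(Y,\theta)\longmapsto(h_uY,\theta+uw).
\end{equation}

A vertical handle $C$ determines a bend, up to sign. Choose a transverse orientation of $C$. On each lift of $C$, let $\nu=1$ if $x$ increases in the chosen direction and $\nu=-1$ otherwise. Let $\nu=0$ off the lifts of $C$. Define
\begin{equation}\label{psi}
\psi_C=\int\Bigl(\int\nu\,dx\Bigr)dx.
\end{equation}
Both integrands are locally functions of $x$, so the integrals do not depend on the path. The form $\nu\,dx$ descends to the surface, so the values of $\psi_C$ at the vertices satisfy (\ref{bend}).

The map $(x,y+\tau\psi_C)$ develops an affine structure whose non-vertical geodesics are the $C^1$ curves with
\begin{equation}\label{fall}
y''=-\tau\nu.
\end{equation}
For small $\tau$, the edges of a fixed triangulation can be replaced by $C^1$-close geodesics of this structure. So this structure is $X_{\tau\psi_C}$.

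\subsection{The Surface}\label{surface}

Take the cylinder $(\R/100\Z)\times[0,1]$ and label its boundary as follows.
$$\begin{array}{c|cccc}
\text{bottom}&[-1,1]&[1,45]&[45,55]&[55,99]\\ \hline
\text{label}&A&D&B&D
\end{array}$$
$$\begin{array}{c|cccccccc}
\text{top}&[-4,6]&[6,14]&[14,22]&[22,35]&[35,48]&[48,50]&[50,73]&[73,96]\\ \hline
\text{label}&B&E_1&E_1&E_2&E_2&A&E_3&E_3
\end{array}$$
Glue equally labelled segments by a translation if they lie on opposite circles, and by a half-turn if they lie on the same circle. The top points $14$, $35$, $73$ become cone points of angle $\pi$. The other nine endpoints become one point $v$ of angle $9\pi$.

The vertical strips over $[-1,1]$ and $[48,50]$ form a vertical cylinder $C_*$ of circumference $2$. Each of its boundary circles is a single saddle connection at $v$. The two leave the bottom at $\pm1$, and the angle between them there, measured across $D$, is $\pi$. There are five other vertical rays at $v$. Their first four crossings of the horizontal cylinder have the following $x$-coordinates.
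$$\begin{array}{ll}
\text{starting at the top:}&(96,4,53,93),\quad(6,94,52,3),\quad(22,78,68,32);\\
\text{starting at the bottom:}&(45,25,75,71),\quad(55,91,9,19).
\end{array}$$
None of these rays reaches a cone point within length $4$. So their initial segments of length $2$ are disjoint.

Now we adjust the cone angles by inserting very short segments into the top circle, glued in pairs by half-turns. We shorten the $E_i$ to make room. First insert $r-3$ words of the form $EE$ at the point $22$, using a new label each time. Each creates a cone point of angle $\pi$ and adds $\pi$ to the angle at $v$. We now have $r$ points of angle $\pi$, and $v$ has angle $(r+6)\pi$.

Next, a word of the form $EE'EE'$ has all five of its endpoints identified. So inserting one at a cone point adds $4\pi$ to the angle there. By (\ref{adm}), we can insert such words near $22$ and at the $r$ points so as to reach the angles $a\pi,b_1\pi,\dots,b_r\pi$. Call the resulting surface $X_*$. After scaling, it lies in $\cQ$.

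If the inserted segments are short enough, every vertical ray at $v$ outside the boundary of $C_*$ stays close to one of the five listed rays for length $4$. Hence $C_*$ is a handle of $X_*$.

\subsection{The Closed Geodesic}

\begin{lemma}[Model]\label{model}
The pair $(X_*,\psi_{C_*})$ closes.
\end{lemma}

\begin{proof}
Take $\tau>0$ small, and take $\nu=1$ on both strips in the coordinates above. By (\ref{fall}), a geodesic is straight outside the strips. Its rate of climb drops by $2\tau$ each time it crosses one. The strips are centered at $0$ and $49$ modulo $100$.

Leave $(25,0)$ to the right, climbing at rate $2.02\,\tau$. At $x=125$ the height is
$$202\tau-2\tau(125-49)-2\tau(125-100)=0,$$
and we are descending at rate $1.98\,\tau$. Passing through $D$, we leave $(75,0)$ to the left, climbing at rate $1.98\,\tau$. At $x=-25$ the height is
$$198\tau-2\tau(49+25)-2\tau(0+25)=0,$$
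and we are descending at rate $2.02\,\tau$. Passing through $D$ again returns us to the initial point and direction.

Both arcs are concave. Apart from their endpoints they lie in $0<y<1$, so they avoid the cone points. Each arc is a loop around the horizontal cylinder, and the two go in opposite directions. So the closed geodesic is null-homologous in $X_*^\circ$.
\end{proof}

By Lemma \ref{open}, the conclusion survives a small change in the width of $C_*$. It also survives scaling and the maps $g_t$. So there is an open interval $I\subset(0,1)$, containing the fraction of the area of $X_*$ taken up by $C_*$, with the following property.

\begin{itemize}
\item[$(*)$] Whenever $\ell w\in I$, some $X'\in\cQ$ has a vertical handle $C'$ of circumference $\ell$ and width $w$ such that $(X',\psi_{C'})$ closes.
\end{itemize}

\section{Proof of Theorem \ref{closing}}\label{sclosing}

We first find a handle on which the given shear class is nonzero. We then twist about this handle many times, which brings the given bend close to the model.

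\subsection{The Spanning Lemma}

\begin{lemma}[Spanning]
For almost every $X\in\cQ$, the core curves of the handles with area in $I$ span $H_1(X^\circ;\R)$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be a component of the space of marked surfaces over $\cQ$. It maps onto $\cQ$, and the marking identifies the groups $H_1(X^\circ;\R)$. Let $W_X$ be the span in question. Handles persist, so $W_X\subset W_{X'}$ for $X'$ near $X$. Hence the set where $\dim W_X$ is largest is open, and $W_X$ is locally constant on it.

The complement of this set is the preimage of a closed invariant proper subset of $\cQ$. By (D), it is a countable union of submanifolds of real codimension at least $2$. So our open set is connected and has full measure, and $W_X$ is a fixed space $W$ on it. By persistence, $W$ contains every $W_X$.

Any mapping class preserving $\mathcal T$ preserves $W$. This applies to the Dehn twist about the core $\gamma$ of any cylinder on any surface in $\mathcal T$, since the twist is realized by shearing the cylinder. The formula for the action of a twist on homology gives the following rule: \emph{if such a core $\gamma$ has nonzero intersection number with an element of $W$, then $\gamma\in W$.}

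We apply the rule to surfaces with the gluing pattern of $X_*$. We may change the lengths of the labelled segments, keeping the two circles equally long, and we may rotate the top circle. These surfaces form a connected family.

The core of $C_*$ lies in $W$. It has intersection number $\pm2$ with the horizontal core $\eta$, so $\eta\in W$. Joining the two copies of $A$ gives a cylinder whose core $\gamma_A$ crosses $\eta$ once, so $\gamma_A\in W$. In the same way $\gamma_B\in W$.

Let $E$ be any other top label. Give $D$ and $E$ lengths close to half the circumference, and make all other segments short. There are two ways to place the copies of $E$ nearly above the copies of $D$. Each gives a closed geodesic $\gamma_E^\pm$, made of two parallel arcs joining the copies of $D$ to the copies of $E$. These arcs cut the horizontal cylinder into two disks. The bottom segments $A$ and $B$ lie in different disks. The top segments $A$ and $B$ lie in the same disk, since they do not separate the two copies of $E$. Hence $\gamma_E^\pm$ has odd intersection number with $\gamma_A+\gamma_B$, and so $\gamma_E^\pm\in W$.

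The punctured surface is an annulus with one band attached for each label. So $H_1/\R\eta$ has a basis indexed by the labels. In this basis our curves are, up to sign, $A$, $B$ and $D\pm E$. They span.
\end{proof}

\subsection{The Twist Lemma}

Consider the lower triangular maps $p_u(x,y)=(x/u,\,uy-x)$. We have
\begin{equation}\label{quarter}
p_uh_u(x,y)=(y+x/u,\,-x).
\end{equation}
So $p_u$ is $h_{-u}$ followed by a map which tends to a quarter turn as $u\to\infty$.

\begin{lemma}[Twist]
Let $C$ be a horizontal handle on $X$, of circumference $\ell$, built from $Y$. Suppose that $Y$ has no horizontal saddle connection and that the horizontal flow on its double cover is uniquely ergodic. Suppose that $u_j\to\infty$ and $p_{u_j}(X,C)\to(X',C')$, where $C'$ is a vertical handle. Let $\phi$ be a bend of $X$ with shear class $c$. Then, along a subsequence,
$$(p_{u_j}X,\,u_j^{-2}\phi)\longrightarrow(X',\pm\kappa\psi_{C'}),\qquad \kappa=c(C)/\ell.$$
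\end{lemma}

\begin{proof}
Fix a triangulation of $X$ and write $d\phi=F\,dx+G\,dy$ as in (\ref{FG}). Orient the core of $C$. On each lift of $C$, let $\nu=\pm1$ according to whether $x$ increases along the core. Let $\nu=0$ elsewhere. Along a segment inside $C$, the change in $F$ is
\begin{equation}\label{inside}
\kappa\int\nu\,dx+O(1).
\end{equation}

Next consider a horizontal segment of length $L$ outside $C$. Away from the singular leaves, this is also a horizontal segment of $Y$. The change in $F$ is a weighted count of its crossings with finitely many fixed transversals. Lift the segment so that it points to the right on the double cover of $Y$. By unique ergodicity, the change in $F$ is $kL+o(L)$ uniformly, for some constant $k$. The reversed segment also has a lift pointing to the right. So $k=-k$, and the change is $o(L)$.

The same holds for segments outside $C$ whose lengths tend to infinity and whose slopes tend to $0$. To see this, cut them into pieces of a large fixed length $L$. A limit of such pieces is a horizontal path which turns by $\pi$, outside $C$, at each cone point it meets. The only horizontal saddle connections are the two boundary circles of $C$. The path can pass from one to the other through the sector of angle $\pi$. It cannot do so through the sector of angle $2m\pi$. So it meets cone points at most three times, and these contribute $O(1)$. Thus $F$ eventually changes by $o(L)$ on every piece, as required.

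Now write $u=u_j$. Take a triangulation of $X'$ which includes the boundary of $C'$, and transfer it to $p_uX$ and then to $X$. Pass to a subsequence along which $\nu$ corresponds to a fixed transverse orientation of $C'$. Join a base vertex $o$ to a vertex $p$ by an edge path independent of $j$. Measured in $X$, its edges have width $O(u)$ and height $O(1)$, and it turns through a bounded angle at each vertex. Each edge lies either in the closure of $C$ or outside $C$.

Along an outside edge, $F$ varies by $o(u)$. This is clear for portions of length at most $\sqrt u$, and it follows from the previous paragraph for longer portions. Normalize so that $\phi(o)=0$ and $F=0$ at the start of a fixed edge at $o$. With (\ref{inside}) we get
$$\frac Fu=\kappa\int\nu\,\frac{dx}{u}+o(1)$$
uniformly along the path. Since $\int G\,dy=O(1)$, we conclude that
$$\frac{\phi(p)}{u^2}=\kappa\int\Bigl(\int\nu\,\frac{dx}u\Bigr)\frac{dx}u+o(1).$$
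But $x/u$ is the horizontal coordinate of $p_uX$. So the right side converges to $\kappa\psi_{C'}(p)$, by (\ref{psi}).
\end{proof}

\subsection{The End of the Proof}

The surfaces of $\cQ'$ with numbered rays form a finite cover of $\cQ'$, on which a connected finite cover of $SL_2(\R)$ acts. Rotation through $\pi$ fixes the surface and shifts the numbering by one. So this action is ergodic, by (B). By the Howe--Moore theorem \cite{HM}, $h_u$ is mixing in any ergodic probability-preserving action of such a group. The product of a mixing flow with a rotation flow on a circle is ergodic. Hence the flow (\ref{horo}) is ergodic for each $\ell$ and $w$, with respect to a measure of full support.

Call a horizontal handle \emph{typical} if $Y$ satisfies the hypotheses of the Twist Lemma and the backward orbit of $(Y,\theta)$ accumulates everywhere. By ergodicity, (C) and Fubini's theorem, almost every horizontal handle is typical.

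Any non-vertical handle is made horizontal by a unique shear $(x,y)\mapsto(x,y+\beta x)$. The space of surfaces with a chosen handle is covered by countably many of the charts in \S\ref{handles}. So Fubini's theorem shows that, for almost every $X$, every handle is non-vertical and becomes typical after this shear. Take such an $X$ which also satisfies the Spanning Lemma.

Let $\phi$ be a bend of $X$ with shear class $c\ne0$. There is a handle $C$ with area in $I$ and $c(C)\ne0$. By Lemma \ref{open}, we may shear $X$ so that $C$ is horizontal and typical. Take $(X',C')$ from $(*)$, with the same circumference and width as $C$. By typicality and (\ref{quarter}), there are $u_j\to\infty$ with $p_{u_j}(X,C)\to(X',C')$.

By the Twist Lemma, a subsequence of $(p_{u_j}X,u_j^{-2}\phi)$ converges to $(X',\pm\kappa\psi_{C'})$, with $\kappa\neq0$. This limit closes. By openness, some term of the sequence closes. By invariance, so does $(X,\phi)$. \qed

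\section{Nearly Isosceles Triangles}\label{sisos}

Here we prove Theorem \ref{isos}. The chain of rhombi and the recurrence argument are standard for right triangles; see \cite{CHK,T1}. The role of mirror symmetry for stable paths in isosceles triangles is discussed in \cite[\S3]{HS} and \cite{B}.

Let $\alpha$ be the base angle of $T$, so that $\xi=e^{i\alpha}$ is transcendental. Let $R_0$ be the rhombus formed by $T$ and its mirror image in the base. We take the base horizontal and the sides of length $1$. Let $J$ be the vertical diagonal of $R_0$.

For $k\in\Z$, let $R_k$ be a copy of $R_0$ rotated by $2k\alpha$. The rhombi $R_k$ and $R_{k+1}$ each have two sides in the direction $(2k+1)\alpha$. Glue these in pairs by translations. With its corners removed, the resulting surface $S_\infty$ is a $\Z$-cover of $DT$. Reflection in $J$ extends to a symmetry $\sigma$ of $S_\infty$. It takes $R_k$ to $R_{-k}$ and exchanges the two equal sides of $T$.

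\begin{lemma}\label{perp}
Almost every horizontal leaf through $J$ is closed. Every closed horizontal leaf through $J$ folds to a stable path.
\end{lemma}

\begin{proof}
Consider the points of $J$ whose forward leaves never return to $J$. These leaves are disjoint. So almost all of them leave $R_{-k}\cup\dots\cup R_k$, which has finite area. The exits have total height $2|\sin(2k+1)\alpha|$. This is arbitrarily small for suitable $k$, since $\alpha/\pi$ is irrational. So almost every leaf returns. A leaf which crosses $J$ twice is reversed by $\sigma$ about both crossings, and hence is closed.

Let $\gamma$ be a closed leaf through $J$. Let $n_1$ and $n_2$ count its crossings with the lifts of the two equal sides of $T$, a crossing being positive when $k$ increases. These two numbers determine its homology class in $DT$. Since $\gamma$ is closed on $S_\infty$, we have $n_1+n_2=0$. The symmetry $\sigma$ changes $(n_1,n_2)$ to $(-n_2,-n_1)$. It also reverses $\gamma$, so $n_1=n_2$. Thus both numbers vanish, and Lemma \ref{stable} applies.
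\end{proof}

\begin{lemma}\label{cross}
Every horizontal saddle connection on $S_\infty$ crosses $J$.
\end{lemma}

\begin{proof}
Every horizontal chord of $R_0$ crosses $J$. So a horizontal saddle connection which does not cross $J$ stays in the rhombi with $k\ge1$, or in those with $k\le-1$. By symmetry, assume the first case. Its displacement is an integer combination of the side vectors $\xi,\xi^3,\xi^5,\dots$. So it equals $f(\xi)$, where $f$ is a nonzero integer polynomial with no constant term. The displacement is real, so $f(\xi)=f(\xi^{-1})$. This is impossible for transcendental $\xi$.
\end{proof}

Suppose that the closed leaves through $J$ formed only finitely many cylinders. Their union has finite area, so the frontier of its closure contains a horizontal saddle connection. By Lemma \ref{cross}, this saddle connection crosses $J$. But by Lemma \ref{perp} the cylinders cover $J$ up to finitely many points. So they lie on both sides of the saddle connection, which is a contradiction.

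Thus there are infinitely many such cylinders. The deck group of $S_\infty$ rotates directions by multiples of $2\alpha$, so a cylinder on $DT$ has at most one horizontal lift. A family of parallel periodic paths in $T$ comes from at most two cylinders on $DT$. Hence $T$ has infinitely many stable periodic paths. Any $m$ of them persist on a common neighborhood of $T$. \qed

\end{document}
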